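\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\AVR{\mathrm{AVR}}
\def\Vol{\mathrm{Vol}}
\def\inj{\mathrm{inj}}
\def\heat{\left(\frac{\partial}{\partial t}-\Delta_{g(t)}\right)}
\def\a{\alpha}
\def\b{\beta}
\def\R{\mathbb{R}}

\begin{document}

\title[A soul theorem for Type III Ricci flows]{A soul theorem for Type III Ricci flows and weakly PIC1 manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a complete weakly PIC1 manifold whose universal cover has Euclidean volume growth is diffeomorphic to a flat manifold. In particular, the Pan--Rong conjecture holds under this curvature condition. We deduce this from a soul theorem for possibly collapsed Type III Ricci flows with $\Ric\geq-\b t^{-1}$, valid in the sharp range $\b<\frac12$. We also prove that every complete weakly PIC1 expanding breather is a gradient soliton.
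\end{abstract}

\maketitle

\section{Introduction}

By the soul theorem of Cheeger--Gromoll \cite{CG}, a complete manifold of non-negative sectional curvature is a vector bundle over a closed manifold. Under $\Ric\geq0$, even the finite generation of the fundamental group, conjectured by Milnor \cite{Milnor}, fails by the work of Bru\`e--Naber--Semola \cite{BNS}. Pan and Rong \cite{PR} conjectured that finite generation does hold when the universal cover has Euclidean volume growth. They proved this when the growth is almost maximal. The conjecture is also known under stability assumptions on the cones at infinity \cite{Pan}, and it was recently confirmed in dimension five by Huang \cite{Huang}. In this paper we study the problem in all dimensions under the following curvature condition.

\begin{defn}
A Riemannian manifold $(M^n,g)$, $n\geq3$, is weakly PIC1 if $M\times\R$ has non-negative isotropic curvature.
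\end{defn}

This condition implies $\Ric\geq0$, and the two agree when $n=3$; see \cite{ToppingPIC} for a survey. Three-manifolds with $\Ric\geq0$ were classified by Liu \cite{Liu}. In higher dimensions, He and Lee \cite{HeLee} proved that a complete weakly PIC1 manifold with Euclidean volume growth is diffeomorphic to $\R^n$. Chen and Ma \cite{ChenMa} recently obtained the same conclusion under non-negative second intermediate Ricci curvature, provided that $r^{1-n}\Vol\,B(p,r)$ is unbounded. If only $r^{2-n}\Vol\,B(p,r)$ is unbounded, they show that $\pi_1(M)$ embeds in $\mathbb{Q}$, and they identify $M$ when this group is finitely generated. These results impose volume growth on $M$ itself. The method of Cheeger--Gromoll is not directly available, since the Busemann function of a PIC1 manifold need not be proper \cite{Xue}.

Our first result determines the diffeomorphism type under the hypothesis of Pan--Rong.

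\begin{thm}\label{thm:main-1}
Let $(M^n,g_0)$ be a complete manifold whose universal cover has Euclidean volume growth. Assume that either
\begin{enumerate}
\item[(i)] $g_0$ is weakly PIC1; or
\item[(ii)] $g_0$ is K\"ahler, with non-negative Ricci curvature and non-negative orthogonal bisectional curvature.
\end{enumerate}
Then $M$ is diffeomorphic to a complete flat manifold. In particular, $\pi_1(M)$ is finitely generated and has a free abelian subgroup of index at most $C(n)$.
\end{thm}

Every complete flat manifold satisfies the hypotheses in case (i), so the list cannot be shortened.

The manifolds in Theorem~\ref{thm:main-1} carry immortal Ricci flows with curvature decaying like $t^{-1}$. We will read off the topology from such a flow, using very little of the sign of its curvature. Below, $K$ denotes sectional curvature and $\mathcal{R}$ denotes scalar curvature. All manifolds are connected.

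\begin{defn}
Let $\a>0$ and $\b\geq0$. An $(\a,\b)$-flow is a complete Ricci flow $g(t)$ on $M\times(0,+\infty)$ such that
$$|K(g(t))|\leq\a t^{-1},\qquad \Ric(g(t))\geq-\b t^{-1}g(t).$$
\end{defn}

No lower bound on volume or injectivity radius is assumed. If the two bounds hold only for large $t$, a translation in time produces an $(\a,\b)$-flow.

\begin{thm}\label{thm:main-2}
Let $(M^n,g(t))$ be an $(\a,\b)$-flow with $\b<\frac12$. Then
\begin{enumerate}
\item[(a)] the universal cover of $(M,g(t))$ has injectivity radius at least $\frac\pi2\sqrt{t/\a}$;
\item[(b)] $M$ is diffeomorphic to the total space of a flat orthogonal vector bundle over a closed infranilmanifold;
\item[(c)] if $\b=0$, then the universal cover has Euclidean volume growth and $M$ is diffeomorphic to a complete flat manifold.
\end{enumerate}
\end{thm}

In (b) the base may be a point and the rank may be zero.

\begin{rem}
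The range of $\b$ is sharp. Every complete hyperbolic manifold carries a flow with $\a=\frac1{2(n-1)}$ and $\b=\frac12$. For the same reason, the special case that (b) holds whenever $\limsup_{t\to\infty}t\sup_M|K|<\frac1{2(n-1)}$ is also sharp. Non-flat infranilmanifolds do occur in (b), since
$$(3t)^{1/3}(dx^2+dy^2)+(3t)^{-1/3}(dz-x\,dy)^2$$
is a flow with $\b=\frac16$ on every quotient of the Heisenberg group.
\end{rem}

The possible collapse of Type III flows with $\Ric\geq0$ has been a central difficulty in the pinching problem. Lott \cite{Lott} dealt with it in dimension three. Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST} bypassed it in all dimensions by pulling the flow back under an exponential map. Part (a) shows that the universal cover never collapses. As a consequence, we remove the hypothesis that $\Ric$ be positive definite at a point from \cite[Theorem 1.9]{DLSST}; see Corollary~\ref{cor:gap}.

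For closed $M$, part (b) is immediate from the almost flat manifold theorem \cite{Gromov,Ruh}. For open $M$, the theory of Cheeger--Fukaya--Gromov \cite{CFG} describes small balls at each fixed time, and the difficulty is that this description might keep changing as $t\to\infty$. The closest precedent is the theorem of Belegradek--Kapovitch \cite{BK}, building on Bowditch \cite{Bowditch}, which finds the same bundles as quotients of horospheres in pinched negative curvature. Their parallel transport through infinity has a counterpart here. We show that parallel transport along the flow converges, in Uhlenbeck's gauge, to that of a flat connection. At scales between $t^\b$ and $t^{1/2}$, this forces every limit of the orbits of the deck group to be a subgroup of $\R^n$. A comparison of scales, in the spirit of \cite{Pan}, shows that these subgroups are linear subspaces. Smoothing the orbit then produces the soul.

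Our second application concerns breathers. A Ricci flow on $M\times[t_1,t_2]$ is an \emph{expanding breather} if $g(t_2)=\lambda\phi^*g(t_1)$ for some $\lambda>1$ and some diffeomorphism $\phi$. Closed breathers are solitons \cite{Perelman}, but Topping \cite{ToppingB} constructed complete expanding breathers which are not. Cheng and Zhang \cite{ChengZhang} excluded such examples under the weakly PIC2 condition and under non-negative bisectional curvature, where a differential Harnack inequality is available. Combining our non-collapsing estimate with a theorem of Chan--Lee--Peachey \cite{CLP}, we obtain the following, with no bound on the curvature.

\begin{cor}\label{cor:breather}
Every complete weakly PIC1 expanding breather is an expanding gradient Ricci soliton. In particular, this holds for three-dimensional expanding breathers with $\Ric\geq0$.
\end{cor}

We do not prove the Pan--Rong conjecture under $\Ric\geq0$ alone, and we do not obtain an isometric splitting of the universal cover. Thus our results do not settle the conjecture, recorded in \cite{ToppingPIC}, that an open strictly PIC1 manifold is diffeomorphic to $\R^n$.

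\medskip
Section 2 lists the known results that we use. In section 3 we prove that the universal cover is non-collapsed, and in section 4 we construct the limiting parallel transport. Section 5 contains the construction of the soul. In section 6 we specialize to $\Ric\geq0$ and prove the remaining statements.

\section{Preliminaries on Type III Ricci flows}

We write $d_t$, $B_t$ and $L_t$ for distance, balls and length with respect to $g(t)$, and $\AVR$ for the asymptotic volume ratio. Unless stated otherwise, $C$ denotes a constant depending only on $n,\a,\b$. Integrating the equation of an $(\a,\b)$-flow gives
\begin{equation}\label{eqn:metric}
(t/s)^{-2(n-1)\a}g(s)\leq g(t)\leq(t/s)^{2\b}g(s),\qquad 0<s\leq t,
\end{equation}
where the upper bound uses only the lower bound on $\Ric$. By Shi's estimates \cite{Shi},
\begin{equation}\label{eqn:shi}
|\nabla^m\Rm(g(t))|\leq C(n,m,\a)\,t^{-1-m/2}.
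\end{equation}

We need the distance estimates of Hamilton and Perelman \cite[Lemma 8.3]{Perelman}.

\begin{prop}\label{prop:dist}
Let $g(t)$ be a complete Ricci flow.
\begin{enumerate}
\item[(i)] If $\Ric(g(t))\leq(n-1)k$ on $B_t(p,r)$, then outside this ball and away from the cut locus of $p$,
$$\heat d_t(p,\cdot)\geq-(n-1)\left(\tfrac23kr+r^{-1}\right).$$
\item[(ii)] If $g(t)$ is an $(\a,0)$-flow, then $d_t\leq d_s\leq d_t+C\sqrt t$ for $0<s\leq t$. In particular, $d_t$ converges uniformly to a metric $d_0$ as $t\downarrow0$.
\end{enumerate}
\end{prop}

The next theorem provides the flows to which Theorem~\ref{thm:main-2} will be applied.

\begin{thm}\label{thm:flows}
Let $N^n$ be a non-compact manifold.
\begin{enumerate}
\item[(I)] If $g_0$ is complete, has $\AVR(g_0)>0$, and satisfies (i) or (ii) of Theorem~\ref{thm:main-1}, then for some $\a$ there is an $(\a,0)$-flow on $N$, smooth up to $t=0$, with $g(0)=g_0$.
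\item[(II)] Two complete Ricci flows on $N\times[0,T]$ with the same initial metric coincide, provided that both satisfy $|\Rm|\leq ct^{-1}$ for some $c$.
\item[(III)] For each $v>0$ there are $c,\tau>0$, depending only on $n$ and $v$, with the following property. If $g(t)$, $t\in[0,T]$, is a complete weakly PIC1 Ricci flow and $\Vol_{g(0)}B_0(x,1)\geq v$, then $|\Rm|(x,t)\leq ct^{-1}$ for $0<t\leq\min\{T,\tau\}$.
\end{enumerate}
\end{thm}

Part (I) follows from \cite{ST2,Lai,LeeTam,HeLee} and is stated in this form in \cite[Theorem 2.1]{CLP}. Part (II) is due to Lee \cite{Lee}. Part (III) is a special case of the curvature decay lemma of Simon--Topping \cite{ST1} for $n=3$ and of Lai \cite[Section 3]{Lai} for $n\geq4$. That lemma is local and assumes no bound on the curvature.

The next two results describe the cones at infinity and the flows coming out of them.

\begin{thm}[\cite{CC,Colding}]\label{thm:cone}
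Let $(N^n,g,p)$ be complete with $\Ric\geq0$ and $\AVR(g)>0$, and let $(Y,y)$ be a pointed Gromov--Hausdorff limit of $(N,r_i^{-2}g,p)$ with $r_i\to\infty$. Then $Y$ is a metric cone with vertex $y$. It splits as $\R^k\times Y'$ in such a way that its set of vertices is $\R^k\times\{o\}$. If $Y=\R^n$, then $g$ is flat.
\end{thm}

\begin{thm}[{\cite[Theorem 6.1]{CLP}}]\label{thm:CLP}
Let $(Y,h(t))$ be a weakly PIC1 $(\a,0)$-flow with $\AVR(h(t))\geq v>0$ for all $t$. If $(Y,d_0)$ is a metric cone, then there is a smooth function $u$ on $Y\times(0,+\infty)$ with $2t\,\Ric(h(t))+h(t)=2\nabla^2u$. Thus $h(t)$ is an expanding gradient Ricci soliton.
\end{thm}

Finally, we recall the theorem of Gromov and Ruh.

\begin{thm}[\cite{Gromov,Ruh}]\label{thm:GR}
There is $\varepsilon(a)>0$ such that every closed Riemannian $a$-manifold with $\sup|K|\cdot\mathrm{diam}^2\leq\varepsilon(a)$ is diffeomorphic to an infranilmanifold.
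\end{thm}

\section{Non-collapsing of the universal cover}

In this section the curvature only needs to be controlled near one point. Set $\ell_t=\pi\sqrt{t/\a}$. The following is a parabolic version of Klingenberg's long homotopy argument.

\begin{prop}\label{prop:inj}
Let $g(t)$, $t>0$, be a complete Ricci flow on a simply connected manifold $N$ with $\Ric\geq-\b t^{-1}g$, where $0\leq\b<\frac12$. Suppose that for some $p\in N$,
\begin{equation}\label{eqn:local}
|K(g(t))|\leq\a t^{-1}\quad\text{on }B_t(p,\ell_t),\quad\forall t>0.
\end{equation}
Then $\inj_{g(t)}(p)\geq\frac12\ell_t$ for all $t>0$.
\end{prop}

\begin{proof}
By the Rauch comparison theorem, $\exp_p^{g(t)}$ is a local diffeomorphism on the open ball of radius $\ell_t$. By the Gauss lemma, every curve from $p$ of length less than $\ell_t$ therefore lifts uniquely to a curve in this ball starting at the origin.

Suppose that $\inj_{g(s)}(p)<\frac12\ell_s$. By Klingenberg's lemma there is a non-constant $g(s)$-geodesic loop $c$ at $p$ with $L_s(c)<\ell_s$. For $t\geq s$ we have
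$$L_t(c)\leq(t/s)^\b L_s(c)<\ell_t,$$
so $c$ lifts under $\exp_p^{g(t)}$. Let $v(t)\in T_pN$ be the endpoint of the lift. It depends continuously on $t$ and satisfies $\exp_p^{g(t)}v(t)=p$. Hence either $v(t)=0$ or $|v(t)|_{g(t)}\geq\inj_{g(t)}(p)$. The injectivity radius at $p$ is bounded below on compact time intervals, and $v(s)\neq0$. It follows that $v(t)\neq0$ for all $t\geq s$.

On the other hand, $c$ is homotopic to the constant loop through smooth loops based at $p$, of $g(s)$-length at most some $\Lambda$. Since $\b<\frac12$, we have $(t/s)^\b\Lambda<\ell_t$ for large $t$. At such a time the whole homotopy lifts. The endpoints of the lifts vary continuously in a discrete set, so $v(t)=0$. This is a contradiction.
\end{proof}

Applying this at each point of the universal cover proves Theorem~\ref{thm:main-2}(a). When $\b=0$, we can carry the resulting volume bound back to earlier times.

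\begin{prop}\label{prop:avr}
In the setting of Proposition~\ref{prop:inj}, suppose that $\b=0$. Then $\AVR(g(s))\geq v(n,\a)>0$ for all $s>0$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:dist}(i), there is $b(n,\a)>0$ such that $w=d_t(p,\cdot)+2b\sqrt t$ satisfies $\heat w\geq0$ outside $B_t(p,\ell_t)$ and away from the cut locus. Fix a smooth non-increasing function $\psi$ with $\psi=1$ on $(-\infty,1]$, $\psi=0$ on $[2,\infty)$ and $\psi''\geq-C\psi$. For $T>s$, put
$$A=\ell_T+2b\sqrt T,\qquad\varphi=\psi(w/A)\quad\text{on }N\times[s,T].$$
The function $\varphi$ is Lipschitz and is supported in the compact set $\overline{B_T(p,2A)}$. Where $w>A$ we have $d_t(p,\cdot)>\ell_t$. Therefore
$$\heat\varphi\leq-A^{-2}\psi''(w/A)\leq CT^{-1}\varphi.$$
This also holds in the sense of distributions, because $\psi'\leq0$ and $d_t(p,\cdot)$ is locally semiconcave away from $p$. Since $\mathcal{R}\geq0$, we obtain
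$$\frac{d}{dt}\int_N\varphi\,d\mu_{g(t)}\leq CT^{-1}\int_N\varphi\,d\mu_{g(t)}.$$
Integrating over $[s,T]$ gives
$$\Vol_{g(T)}B_T(p,\ell_T)\leq C\,\Vol_{g(s)}B_s(p,2A).$$
By Proposition~\ref{prop:inj} and G\"unther's volume comparison, the left hand side is at least $C^{-1}T^{n/2}$. As $A$ is a fixed multiple of $\sqrt T$, the result follows by letting $T\to\infty$.
\end{proof}

\section{Parallel transport at infinite time}

In this section and the next, $(M,g(t))$ is an $(\a,\b)$-flow with $\b<\frac12$. We lift the flow to the universal cover $N$, denote the deck group by $\Gamma$, and fix $p\in N$ with image $\bar p\in M$. Let $P^t_c$ be $g(t)$-parallel transport along a curve $c$. The important feature of the next proposition is that $\rho$ does not depend on $t$.

\begin{prop}\label{prop:frame}
There are a homomorphism $\rho:\Gamma\to O(n)$ and linear isometries $E_t(x):\R^n\to(T_xN,g(t))$, for $x\in N$ and $t\geq1$, such that
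\begin{enumerate}
\item[(i)] $d\gamma\circ E_t(x)=E_t(\gamma x)\circ\rho(\gamma)$ for all $\gamma\in\Gamma$;
\item[(ii)] for every piecewise smooth curve $c$ from $x$ to $x'$,
$$\|P^t_c\circ E_t(x)-E_t(x')\|\leq Ct^{-1/2}L_t(c).$$
\end{enumerate}
In particular, $E_t(x)$ is continuous in $x$.
\end{prop}

\begin{proof}
Following Uhlenbeck, define bundle isometries $\iota_t:(TN,g(1))\to(TN,g(t))$ by $\partial_t\iota_t=\Ric\circ\iota_t$ and $\iota_1=\mathrm{id}$. They commute with $\Gamma$. The connection $D^t=\iota_t^{-1}\nabla^{g(t)}\iota_t$ preserves $g(1)$, and its parallel transport along $c$ is $\Pi^t_c=\iota_t^{-1}P^t_c\iota_t$. We have
$$\partial_tD^t_X=\iota_t^{-1}\left((\partial_t\nabla)_X+\nabla_X\Ric\right)\iota_t.$$
By \eqref{eqn:shi}, this has norm at most $Ct^{-3/2}|X|_{g(t)}$. Differentiating the equation of parallel transport in $t$, we find $\|\partial_t\Pi^t_c\|\leq Ct^{-3/2}L_t(c)$. By \eqref{eqn:metric}, the limit $\Pi^\infty_c$ exists and
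\begin{equation}\label{eqn:transport}
\|\Pi^t_c-\Pi^\infty_c\|\leq CL_t(c)\int_t^\infty s^{-3/2}(s/t)^\b\,ds\leq Ct^{-1/2}L_t(c).
\end{equation}

If $c$ is a loop, it bounds a Lipschitz disc $Q$. The standard estimate of holonomy by curvature and area (see \cite[Section 6.2]{BuserKarcher}) gives
$$\|\Pi^t_c-\mathrm{id}\|\leq Ct^{-1}\mathrm{Area}_{g(t)}(Q)\leq Ct^{2\b-1}\mathrm{Area}_{g(1)}(Q)\to0.$$
Hence $\Pi^\infty_c$ depends only on the endpoints of $c$, and we denote it by $\Pi_{x,x'}:T_xN\to T_{x'}N$. These maps satisfy
$$\Pi_{x',x''}\Pi_{x,x'}=\Pi_{x,x''},\qquad d\gamma\circ\Pi_{x,x'}=\Pi_{\gamma x,\gamma x'}\circ d\gamma.$$
Identify $(T_pN,g(1))$ with $\R^n$, and set
$$\rho(\gamma)=\Pi_{\gamma p,p}\circ d\gamma_p,\qquad E_t(x)=\iota_t\circ\Pi_{p,x}.$$
The two identities show that $\rho$ is a homomorphism and that (i) holds. Property (ii) is \eqref{eqn:transport}.
\end{proof}

\begin{lma}\label{lma:displacement}
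For every $R>0$ there is $C_R=C(n,\a,\b,R)$ such that for all $t\geq1$, $\gamma\in\Gamma$ and $x\in B_t(p,R\sqrt t)$,
$$d_t(x,\gamma x)\leq C_R\left(d_t(p,\gamma p)+\sqrt t\,\|\rho(\gamma)-I\|\right).$$
\end{lma}

\begin{proof}
Write $x=\exp_p(E_t(p)v)$ with $|v|\leq R\sqrt t$. Then $\gamma x=\exp_{\gamma p}(E_t(\gamma p)\rho(\gamma)v)$. We join these two tangent vectors by parallel transport along a minimizing geodesic from $p$ to $\gamma p$, followed by a segment in $T_{\gamma p}N$. By Proposition~\ref{prop:frame}, the segment has length at most
$$R\sqrt t\left(Ct^{-1/2}d_t(p,\gamma p)+\|\rho(\gamma)-I\|\right).$$
Since $|K|\leq\a t^{-1}$, the Jacobi equation bounds the differential of $\exp:TN\to N$, with respect to the Sasaki metric, by $C(n,\a,R)$ on vectors of length at most $R\sqrt t$. The estimate follows.
\end{proof}

\section{Construction of the soul}

Fix $\mu\in(\b,\frac12)$, and set $\kappa=\mu-\b$ and $\hat g(t)=t^{-2\mu}g(t)$. Distances and balls for $\hat g(t)$ are denoted by $\hat d_t$ and $\hat B_t$. By \eqref{eqn:metric},
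\begin{equation}\label{eqn:contract}
\hat g(Lt)\leq L^{-2\kappa}\hat g(t),\qquad\forall L\geq1.
\end{equation}
As $t\to\infty$, the curvature of $(N,\hat g(t))$ and all its derivatives tend to zero, while the injectivity radius tends to infinity. Thus the normal coordinates
$$\Phi_t(v)=\exp_p^{g(t)}\left(t^\mu E_t(p)v\right),\qquad|v|<\tfrac12t^{-\mu}\ell_t,$$
are defined on balls which exhaust $\R^n$, and $\Phi_t^*\hat g(t)$ converges to the Euclidean metric in $C^\infty_{loc}$. All limits in this section are taken in these coordinates.

By Proposition~\ref{prop:frame}(ii), the frame $t^\mu E_t$ converges locally uniformly to the standard frame of $\R^n$. Suppose that $t_i\to\infty$ and that $\gamma_i\in\Gamma$ satisfy $\Phi_{t_i}^{-1}(\gamma_ip)\to b$ and $\rho(\gamma_i)\to A$. Each $\gamma_i$ is an isometry, so it is determined by its value and its differential at $p$. Proposition~\ref{prop:frame}(i) therefore gives
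\begin{equation}\label{eqn:motion}
\Phi_{t_i}^{-1}\circ\gamma_i\circ\Phi_{t_i}\to(v\mapsto Av+b)\quad\text{locally uniformly.}
\end{equation}

Let $O_t=\Phi_t^{-1}(\Gamma p)$. We call a closed set $W\subset\R^n$ a \emph{limit orbit} if $O_{t_i}\to W$ in the sense of Kuratowski for some $t_i\to\infty$. Every sequence $t_i\to\infty$ has a subsequence along which such a limit exists.

\begin{lma}\label{lma:subgroup}
Suppose that $O_{t_i}\to W$. For every $b\in W$, along a subsequence there are $\tau_i\in\Gamma$ which converge to the translation by $b$. Moreover, $W$ is a closed subgroup of $\R^n$ which is invariant under $\rho(\Gamma)$.
\end{lma}

\begin{proof}
Choose $\gamma_i$ with $\Phi_{t_i}^{-1}(\gamma_ip)\to b$, and pass to a subsequence along which $\rho(\gamma_i)$ converges. For each fixed $j$, \eqref{eqn:contract} gives $\hat d_{t_i}(p,\gamma_jp)\to0$. So we may choose $j(i)\to\infty$ so slowly that $\sigma_i=\gamma_{j(i)}$ satisfies $\hat d_{t_i}(p,\sigma_ip)\to0$. Then $\tau_i=\gamma_i\sigma_i^{-1}$ satisfies
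$$\rho(\tau_i)\to I,\qquad\hat d_{t_i}(\tau_ip,\gamma_ip)\to0.$$
By \eqref{eqn:motion}, $\tau_i$ converges to the translation by $b$. Since $\tau_i^{\pm1}$ preserve the orbit, $W\pm b\subset W$. As $0\in W$, this shows that $W$ is a subgroup. Finally, a fixed $\gamma\in\Gamma$ converges to the linear map $\rho(\gamma)$, which therefore preserves $W$.
\end{proof}

Next we compare different times.

\begin{lma}\label{lma:times}
Suppose that $O_{t_i}\to W$, and let $L_i\geq1$ converge to $L<\infty$. Along a subsequence, $O_{L_it_i}\to BW$ for an invertible linear map $B$ with $\|B\|\leq L^{-\kappa}$.
\end{lma}

\begin{proof}
By \eqref{eqn:metric}, the metrics $g(t)$ with $t\in[t_i,L_it_i]$ are uniformly equivalent. Integrating $|\partial_t\nabla|\leq Ct^{-3/2}$, we see that the Levi-Civita connections at the times $t_i$ and $L_it_i$ differ by $O(t_i^{\mu-1/2})$ in the norm of $\hat g(t_i)$. Hence, in the coordinates $\Phi_{t_i}$, the Christoffel symbols of $g(L_it_i)$ tend to zero locally uniformly, and its geodesics converge to straight lines. It follows that $\Phi_{t_i}^{-1}\circ\Phi_{L_it_i}$ subconverges locally uniformly to a linear map. These maps are uniformly bi-Lipschitz on compact sets, so the limit is invertible and their inverses converge to its inverse $B$. The bound on $\|B\|$ is \eqref{eqn:contract}.
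\end{proof}

\begin{prop}\label{prop:subspace}
There is an integer $a$ such that every limit orbit is an $a$-dimensional linear subspace of $\R^n$.
\end{prop}

\begin{proof}
Let $a$ be the largest dimension of the linear span of a limit orbit. We may assume that $a\geq1$. Call a time $t$ \emph{good} if $O_t$ contains vectors $v_1,\dots,v_a$ with $|\langle v_j,v_k\rangle-\delta_{jk}|\leq\frac1{2n}$. Vectors satisfying these inequalities are linearly independent and have length at most $2$.

Suppose that $O_{t_i}\to W$, where $W$ contains linearly independent vectors $v_1,\dots,v_a$ of length at most $R$. Let $L_i$, $L$ and $B$ be as in Lemma~\ref{lma:times}. The group $BW$ contains the lattice generated by the vectors $Bv_j$, and this lattice is $nRL^{-\kappa}$-dense in an $a$-plane. If $L^\kappa\geq20n^2R$, we may therefore approximate an orthonormal basis of that plane by elements of $BW$, with errors at most $\frac1{20n}$. In that case $L_it_i$ is good for infinitely many $i$.

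By the definition of $a$, this observation shows that there are arbitrarily large good times. Now put $L_0=(40n^2)^{1/\kappa}$. Arguing by contradiction and applying the observation with $R=2$, we find $t_*$ with the following property: if $t\geq t_*$ is good, then every time in $[L_0t,L_0^2t]$ is good. By iteration, all sufficiently large times are good.

Let $W=\lim O_{t_i}$ be any limit orbit, and let $L\geq1$. The times $t_i/L$ are eventually good. Applying Lemma~\ref{lma:times} to a subsequence of them, we see that $W$ contains a lattice which is $2nL^{-\kappa}$-dense in an $a$-plane. By the maximality of $a$, this plane is the span of $W$. Since $L$ is arbitrary and $W$ is closed, $W$ equals its span.
\end{proof}

We now replace the orbit by a submanifold.

\begin{prop}\label{prop:soul}
For all large $t$ there are $\Gamma$-invariant, properly embedded $a$-dimensional submanifolds $S_t\subset N$, depending smoothly on $t$, such that
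\begin{enumerate}
\item[(i)] $\sup_{x\in S_t}\hat d_t(x,\Gamma p)\to0$ as $t\to\infty$;
\item[(ii)] if $O_{t_i}\to W$, then $S_{t_i}$ converges to $W$ locally smoothly, with multiplicity one.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a smooth function $\chi$ with $\chi'<0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$. Define
$$\nu_t=c_t\sum_{\gamma\in\Gamma}\delta_{\gamma p},\qquad f_t(x)=\int_N\chi\left(\hat d_t(x,q)^2\right)d\nu_t(q),$$
where $c_t>0$ is chosen so that $f_t(p)=1$. The function $f_t$ is $\Gamma$-invariant. It is smooth in $(x,t)$ once the injectivity radius of $\hat g(t)$ exceeds $2$.

Suppose that $O_{t_i}\to W$. Every $\hat g(t)$-ball of radius $\frac12$ centred on the orbit has $\nu_t$-measure at most $1/\chi(\frac14)$. Hence the measures $\nu_{t_i}$ are locally uniformly bounded. Any weak subsequential limit is supported on $W$, and it is invariant under translations by $W$ by Lemma~\ref{lma:subgroup}. It is therefore a multiple of Lebesgue measure on $W$, and the normalization determines the multiple. Writing $v^\perp$ for the projection of $v$ onto $W^\perp$, we conclude that
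\begin{equation}\label{eqn:flimit}
f_{t_i}\to F(|v^\perp|^2)\ \text{ in }C^\infty_{loc},\qquad F(u)=\frac{\int_{\R^a}\chi(u+|w|^2)\,dw}{\int_{\R^a}\chi(|w|^2)\,dw}.
\end{equation}

Put $\theta=-F'(0)>0$. Choose $\delta\in(0,1)$ such that $2F'(u)\leq-\theta$ and $2F'(u)+4uF''(u)\leq-\theta$ for $0\leq u\leq4\delta^2$. On $\{|v^\perp|\leq2\delta\}$, the Hessian of the limit in \eqref{eqn:flimit} has kernel $W$, and its eigenvalues on $W^\perp$ are at most $-\theta$.

Let $U_t=\{x:\hat d_t(x,\Gamma p)<\delta\}$. Each point of $U_t$ is $\Gamma$-equivalent to a point of $\hat B_t(p,\delta)$, so we may check statements on all of $U_t$ by passing to the limit \eqref{eqn:flimit} along subsequences. In this way we see that for large $t$, the $\hat g(t)$-Hessian of $f_t$ on $U_t$ has $n-a$ eigenvalues below $-\frac34\theta$ and $a$ eigenvalues above $-\frac14\theta$. The eigenvectors of the first group span a smooth $\Gamma$-invariant subbundle $V_t\subset TU_t$.

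Let $\xi_t$ be the orthogonal projection of $\nabla^{\hat g(t)}f_t$ onto $V_t$, and let $S_t\subset U_t$ be the zero set of $\xi_t$. Along the sequence above, $\xi_{t_i}$ converges smoothly to $2F'(|v^\perp|^2)v^\perp$. On $\{|v^\perp|\leq2\delta\}$ this section of $W^\perp$ vanishes exactly along $W$, and it does so transversally. Since $W$ is the limit of the orbits, (i) follows. In particular, $S_t$ stays away from $\partial U_t$. The implicit function theorem gives (ii) and the smooth dependence on $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}(b)]
Let $\Sigma_t=S_t/\Gamma\subset M$. By Proposition~\ref{prop:soul}, for large $t$ the manifold $\Sigma_t$ is closed, and it is the image of a single disc in $S_t$ near $p$ whose intrinsic $\hat g(t)$-diameter tends to zero. Its second fundamental form also tends to zero, and hence so does its curvature. Thus $\Sigma_t$ is connected, and by Theorem~\ref{thm:GR} it is diffeomorphic to an infranilmanifold.

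For large $t$, the $\hat g(t)$-normal exponential map of $S_t$ is an embedding on vectors of length less than $4$. Indeed, any failure of this can be moved by $\Gamma$ into a ball of fixed radius about $p$, where it would contradict Proposition~\ref{prop:soul}(ii). The normal exponential map is $\Gamma$-equivariant, so
$$D_t=\{x\in M:\hat d_t(x,\Sigma_t)\leq3\}$$
is a closed tubular neighbourhood of $\Sigma_t$. Fix $t_0$ such that these properties hold for all $t\geq t_0$, and such that
$$\Sigma_t\subset\hat B_t(\bar p,1)\subset\mathrm{int}\,D_t,\qquad\forall t\geq t_0.$$

By \eqref{eqn:contract}, the balls $\hat B_t(\bar p,1)$ increase with $t$ and exhaust $M$. Hence the isotopy $\Sigma_t$, $t\in[t_0,T]$, takes place in the interior of $D_T$. By the isotopy extension theorem, a diffeomorphism supported in $\mathrm{int}\,D_T$ carries $\Sigma_{t_0}$ to $\Sigma_T$. So every $D_T$ is a closed tubular neighbourhood of the fixed submanifold $\Sigma=\Sigma_{t_0}$.

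Choose $T_k\to\infty$ with $D_{T_k}\subset\mathrm{int}\,D_{T_{k+1}}$. By the uniqueness of closed tubular neighbourhoods \cite[Chapters 4 and 8]{Hirsch}, a diffeomorphism supported in $\mathrm{int}\,D_{T_{k+1}}$ carries $D_{T_k}$ onto the disc subbundle of half the radius. Thus $D_{T_{k+1}}$ is obtained from $D_{T_k}$ by attaching a collar. These domains exhaust $M$, so $M$ is diffeomorphic to the normal bundle of $\Sigma$.

It remains to see that this bundle is flat. Choose $t_i\to\infty$ with $O_{t_i}\to W$. By Lemma~\ref{lma:subgroup}, $W^\perp$ is invariant under $\rho(\Gamma)$. For $x\in S_{t_i}$, compose $E_{t_i}(x)|_{W^\perp}$ with the projection onto the normal space of $S_{t_i}$ at $x$. The resulting bundle map is continuous and $\Gamma$-equivariant by Proposition~\ref{prop:frame}. For large $i$ it is an isomorphism over $S_{t_i}\cap\hat B_{t_i}(p,1)$, and hence over all of $S_{t_i}$. So the normal bundle of $\Sigma_{t_i}$ is isomorphic to the flat orthogonal bundle $(S_{t_i}\times W^\perp)/\Gamma$, and the isomorphism can be made smooth by approximation. Since $\Sigma_{t_i}$ is isotopic to $\Sigma$, the proof is complete.
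\end{proof}

\section{Flows with non-negative Ricci curvature}

From now on $\b=0$. We first show that the soul is flat. For $\gamma\in\Gamma$, write $|\gamma|=d_1(p,\gamma p)$.

\begin{lma}\label{lma:doubling}
For an $(\a,0)$-flow and any $z\in\Gamma$ of infinite order, $|z^{2m}|/|z^m|\to2$ as $m\to\infty$.
\end{lma}

\begin{proof}
Let $m_i\to\infty$. Since $\Gamma$ is discrete, $r_i=|z^{m_i}|\to\infty$. It suffices to prove the claim along a subsequence, so we may assume that $\rho(z^{m_i})$ converges. Choose $j(i)\to\infty$ so slowly that $\sigma_i=z^{m_{j(i)}}$ satisfies $|\sigma_i|=o(r_i)$, and put $\tau_i=z^{m_i}\sigma_i^{-1}$. All these elements commute, so
\begin{equation}\label{eqn:tau}
\rho(\tau_i)\to I,\qquad|\tau_i|=r_i+o(r_i),\qquad|\tau_i^2|=|z^{2m_i}|+o(r_i).
\end{equation}
By Proposition~\ref{prop:avr} and Theorem~\ref{thm:cone}, along a subsequence $(N,r_i^{-1}d_1,p)$ converges to a metric cone $(Y,d,y)$. We may also assume that $\tau_i$ converges to an isometry $\tau$ of $Y$, with $d(y,\tau y)=1$.

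Let $R,\eta>0$ and $t=(\eta Rr_i)^2$. For large $i$ we have $B_1(p,Rr_i)\subset B_t(p,\eta^{-1}\sqrt t)$. For $x$ in the former ball, Proposition~\ref{prop:dist}(ii) and Lemma~\ref{lma:displacement} give
$$d_1(x,\tau_ix)\leq C\eta Rr_i+C_{1/\eta}\left(|\tau_i|+\eta Rr_i\|\rho(\tau_i)-I\|\right).$$
In the limit, $d(x,\tau x)\leq C\eta R+C_{1/\eta}$ on $B(y,R)$. As $\eta$ is arbitrary, the displacement of $\tau$ grows sublinearly.

The point $\tau y$ is a vertex of $Y=\R^k\times Y'$. So $\tau=\tau'\circ\tau''$, where $\tau'$ is a translation of the first factor and $\tau''$ fixes $y$. The displacement of $\tau''$ is again sublinear. It is also homogeneous of degree one, because $\tau''$ commutes with the dilations about $y$. Hence $\tau''$ is the identity, and $d(y,\tau^2y)=2$. The lemma now follows from \eqref{eqn:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}(c)]
The volume growth is given by Proposition~\ref{prop:avr}. By part (b), a finite index subgroup $\Lambda$ of $\Gamma\cong\pi_1(\Sigma)$ is a lattice in the simply connected nilpotent Lie group on which $\Sigma$ is modelled.

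Suppose that $\Lambda$ is not abelian. Looking at the last non-trivial term of its lower central series, we find $\gamma,\sigma\in\Lambda$ such that $z=[\gamma,\sigma]$ is non-trivial and central in $\Lambda$. This element has infinite order, and $z^{m^2}=[\gamma^m,\sigma^m]$. Consequently
$$|z^{4^k}|\leq2^{k+1}(|\gamma|+|\sigma|).$$
But Lemma~\ref{lma:doubling} gives $|z^{4^{k+1}}|\geq3|z^{4^k}|$ for all large $k$, a contradiction.

So $\Lambda$ is abelian. The nilpotent Lie group is then abelian too, and $\Sigma$ is diffeomorphic to a closed flat manifold. The total space of a flat orthogonal bundle over such a manifold carries a complete flat metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
By Theorem~\ref{thm:flows}(I), the lift of $g_0$ to the universal cover is the initial metric of an $(\a,0)$-flow $g(t)$. For each deck transformation $\gamma$, the flow $\gamma^*g(t)$ has the same initial metric and the same curvature bound. Hence $\gamma^*g(t)=g(t)$ by Theorem~\ref{thm:flows}(II). The flow therefore descends to $M$, and Theorem~\ref{thm:main-2}(c) applies. The statement about $\pi_1(M)$ follows from Bieberbach's theorems.
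\end{proof}

\medskip
We finish with two applications to long-time behaviour. Let $(N,g(t))$ be a simply connected $(\a,0)$-flow, let $p\in N$, and let $t_i\to\infty$. By Proposition~\ref{prop:inj} and Hamilton's compactness theorem \cite{Hamilton}, the flows $(N,t_i^{-1}g(t_it),p)$ subconverge to an $(\a,0)$-flow $(Y,h(t),y)$. We call this limit a \emph{blow-down}. By Proposition~\ref{prop:avr} and volume comparison, $\AVR(h(t))\geq v(n,\a)$.

For fixed $s,t>0$ and large $i$, Proposition~\ref{prop:dist}(ii) gives
$$\left|t_i^{-1/2}d_s-t_i^{-1/2}d_{t_it}\right|\leq C\sqrt t.$$
Letting $i\to\infty$ and then $t\downarrow0$, we see that $(Y,d_0,y)$ is a cone at infinity of $(N,g(s))$ for every $s$. By Theorem~\ref{thm:cone}, it is a metric cone with vertex $y$.

\begin{cor}\label{cor:gap}
If an $(\a,0)$-flow $(M,g(t))$ is not flat, then $\liminf_{t\to\infty}t\,\mathcal{R}(x,t)>0$ for every $x\in M$.
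\end{cor}

\begin{proof}
Suppose that $t_i\mathcal{R}(x,t_i)\to0$ for some $t_i\to\infty$. Take a blow-down of the universal cover along $t_i$, based at a lift of $x$. Its scalar curvature vanishes at $(y,1)$. By the strong maximum principle, $h(t)$ is Ricci flat, and hence constant, for $t\in(0,1]$. So the cone $(Y,d_0)$ is a smooth Riemannian manifold, and it must be $\R^n$. By Theorem~\ref{thm:cone}, every $g(s)$ is flat.
\end{proof}

In the weakly PIC1 case, a Type III bound near a single point is enough.

\begin{thm}\label{thm:point}
Let $(M,g(t))$, $t>0$, be a complete weakly PIC1 Ricci flow which satisfies \eqref{eqn:local} for some $\a>0$ and some $p\in M$. Then it is an $(\a',0)$-flow for some $\a'(n,\a)$, and every blow-down of its universal cover is an expanding gradient Ricci soliton.
\end{thm}

\begin{proof}
Condition \eqref{eqn:local} lifts to the universal cover $N$. By Proposition~\ref{prop:avr} and volume comparison, $\Vol_{g(s)}B_s(x,r)\geq v'(n,\a)\,r^n$ for all $x\in N$ and all $r,s>0$. Apply Theorem~\ref{thm:flows}(III) to $r^{-2}g(s+r^2t)$, and let $r\to\infty$. This gives $|\Rm(g(t))|\leq c(t-s)^{-1}$ for all $t>s$. The first claim follows as $s\downarrow0$. Every blow-down of $N$ is weakly PIC1 and comes out of a metric cone, so the second claim follows from Theorem~\ref{thm:CLP}.
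\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:breather}]
After translating time and rescaling, we may assume that $[t_1,t_2]=[1,\lambda]$. Extend the flow to all $t>0$ by
\begin{equation}\label{eqn:periodic}
g(\lambda^kt)=\lambda^k(\phi^k)^*g(t),\qquad k\in\mathbb{Z},\quad t\in[1,\lambda].
\end{equation}
The extension is smooth at the times $\lambda^k$, since the Ricci flow equation expresses all time derivatives in terms of spatial ones.

As $\Ric\geq0$, we have $\phi^*g(1)=\lambda^{-1}g(\lambda)\leq\lambda^{-1}g(1)$. So $\phi$ is a contraction of the complete space $(M,d_1)$, and it has a fixed point $p$. A high iterate of the diffeomorphism $\phi$ maps any given loop into a coordinate ball about $p$. Hence $M$ is simply connected.

The curvature is bounded on the compact set $\overline{B_\lambda(p,\sqrt\lambda)}\times[1,\lambda]$. By \eqref{eqn:periodic}, condition \eqref{eqn:local} therefore holds for a sufficiently large $\a$. Also by \eqref{eqn:periodic}, $\phi^k$ is an isometry from $(M,\lambda^{-k}g(\lambda^kt),p)$ to $(M,g(t),p)$ for all $t$. Thus the flow is one of its own blow-downs, and Theorem~\ref{thm:point} completes the proof.
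\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} I. Belegradek and V. Kapovitch, \emph{Classification of negatively pinched manifolds with amenable fundamental groups}, Acta Math. 196 (2006).

\bibitem{Bowditch} B. H. Bowditch, \emph{Discrete parabolic groups}, J. Differential Geom. 38 (1993).

\bibitem{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).

\bibitem{BuserKarcher} P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem{CLP} P.-Y. Chan, M.-C. Lee and L. T. Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, arXiv:2404.12755.

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

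\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem{ChenMa} H. Chen and L. Ma, \emph{Non-negative second intermediate Ricci curvature and the smooth topology of open manifolds}, arXiv:2612.49800.

\bibitem{ChengZhang} L. Cheng and Y. Zhang, \emph{A no expanding breather theorem for noncompact Ricci flows}, preprint (2021).

\bibitem{Colding} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem{DLSST} A. Deruelle, M.-C. Lee, F. Schulze, M. Simon and P. M. Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem{Gromov} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem{Hamilton} R. S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).

\bibitem{HeLee} F. He and M.-C. Lee, \emph{Weakly PIC1 manifolds with maximal volume growth}, J. Geom. Anal. 31 (2021).

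\bibitem{Hirsch} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem{Huang} H. Huang, \emph{Fundamental groups in the five dimensional Pan--Rong conjecture}, arXiv:2609.09080.

\bibitem{Lai} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. 343 (2019).

\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LeeTam} M.-C. Lee and L.-F. Tam, \emph{K\"ahler manifolds with almost nonnegative curvature}, Geom. Topol. 25 (2021).

\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{Lott} J. Lott, \emph{On 3-manifolds with pointwise pinched nonnegative Ricci curvature}, Math. Ann. 388 (2024).

\bibitem{Milnor} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968).

\bibitem{Pan} J. Pan, \emph{Nonnegative Ricci curvature, stability at infinity and finite generation of fundamental groups}, Geom. Topol. 23 (2019).

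\bibitem{PR} J. Pan and X. Rong, \emph{Ricci curvature and isometric actions with scaling nonvanishing property}, arXiv:1808.02329.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Ruh} E. A. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{ST1} M. Simon and P. M. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. 122 (2022).

\bibitem{ST2} M. Simon and P. M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\bibitem{ToppingB} P. M. Topping, \emph{Nontrivial breathers for Ricci flow}, preprint (2021).

\bibitem{ToppingPIC} P. M. Topping, \emph{Ricci flow and PIC1}, preprint (2023).

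\bibitem{Xue} Xue, \emph{Examples of open manifolds with 2-positive curvature operator and non-proper Busemann functions}, arXiv:2612.41746.

\end{thebibliography}

\end{document}
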